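\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\dist}{\textup{\textsf{d}}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}

\begin{document}

\title{Simple Cubulated Groups That Do Not Split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $D\geq 3$ we construct a compact nonpositively curved cube complex of dimension $D$ whose fundamental group is simple and has cohomological dimension $D$.
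Every action of this group on a complete CAT(0) space of dimension less than $\lfloor D/2\rfloor$ has a fixed point, and this bound is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Jankiewicz and Wise answered a question of Chatterji by finding a compact nonpositively curved cube complex whose fundamental group is nontrivial and has no finite index subgroup that splits \cite{JW}. Their group is a small-cancellation quotient of a free product, so it is relatively hyperbolic and has many infinite quotients. It inherits its lack of finite quotients from the square complexes of Wise \cite{WiseThesis} and of Burger and Mozes \cite{BM2}. The Burger--Mozes groups are even simple, but they are lattices in products of two trees, and so they split. We show here that a cubulated group can be simple and have no splitting. For each $D\geq 3$ we construct a compact nonpositively curved cube complex of dimension $D$ whose fundamental group $\Lambda$ is simple, has cohomological dimension $D$, and fixes a point whenever it acts by isometries on a complete CAT(0) space of dimension less than $\lfloor D/2\rfloor$. No simple group cubulated in dimension $D$ satisfies a better bound. In particular $\Lambda$ does not split when $D\geq 4$, and $4$ is the least dimension in which this can happen. Moreover, any given right-angled Artin group embeds in $\Lambda$ once $D$ is large.

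As far as we know, these are the first simple cubulated groups that do not split, and the first finitely presented simple groups of finite cohomological dimension greater than $2$. The closest earlier work is that of Amir and Lazarovich \cite{AL}, who found simple lattices in the product of a tree and the $2$-dimensional Davis complex of an odd graph. Those lattices split because of the tree factor. The simple Kac--Moody lattices of Caprace and R\'emy \cite{CR} are not cocompact and have torsion. The simple lattices of Titz Mite and Witzel \cite{TW} are $2$-dimensional, and have property~(T), so they are not cubulated. Fournier-Facio and Sun \cite{FS} obtained finitely generated simple groups of every cohomological dimension at least $2$ by imposing infinitely many relations. For lower bounds on the dimension of cubical actions of small-cancellation groups, see \cite{Jankiewicz, Munro}.

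Our groups are lattices in a product of two CAT(0) cube complexes, and we follow the strategy of Burger and Mozes \cite{BM1,BM2}: prove that the projections to the factors are large, apply a normal subgroup theorem, and rule out residual finiteness. The links in our factors are built from Kneser graphs, whose use as a source of large automorphism groups comes from \cite{Lazarovich, AL}. The factors also resemble Farley's complexes of pictures \cite{Farley}. There are three new ingredients. The first is a tiling rule that produces a lattice when both factors have high dimension. The second is a local criterion for a projection to be large, which works in all dimensions. The third is that commuting subgroups within one factor prevent the lattice from being residually finite.

Section~\ref{sec:background} collects the results that we quote. Section~\ref{sec:colorings} describes the two factors. Section~\ref{sec:flexible} gives the local criterion and studies the groups that satisfy it. Section~\ref{sec:lattice} builds the lattice. Section~\ref{sec:main} proves the result described above, which is Theorem~\ref{thm:main}. Section~\ref{sec:example} records the $4$-dimensional example and explains why the bound is optimal.

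\section{Background on lattices in products}\label{sec:background}

\subsection{CAT(0) cube complexes}
We refer to \cite{BH, CS} for the standard facts about CAT(0) spaces and CAT(0) cube complexes. Let $X$ be a locally finite CAT(0) cube complex. The group $\Aut(X)$ is totally disconnected and locally compact, and its vertex stabilizers are compact and open.

A \emph{halfspace} $\hh$ is the set of vertices on one side of a hyperplane, and $\hh^c$ is its complement. For an oriented edge $e$, let $\hh_e$ be the halfspace that contains the terminal vertex of $e$ but not its initial vertex. If distinct edges $e,f$ leave the same vertex and do not span a square, then $\hh_e\cap\hh_f=\emptyset$. An automorphism $g$ \emph{displaces} $\hh$ if $g\hh\cap\hh=\emptyset$.

Let $C$ be a finite convex subcomplex and let $x$ be a vertex of $C$. The hyperplanes crossing $C$ are partially ordered, with $J<J'$ when $J$ separates $x$ from $J'$. We say that the maximal ones are \emph{outermost from $x$}. For an outermost $J$, let $C-J$ be the largest subcomplex of $C$ on the same side of $J$ as $x$. It is convex and is crossed by all the other hyperplanes of $C$. Each remaining vertex of $C$ is joined to $C-J$ by an edge dual to $J$.

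\subsection{Normal subgroups}
An \emph{irreducible lattice} in a product $G_1\times G_2$ of locally compact groups will mean a discrete cocompact subgroup whose projection to each factor is dense. We use the following case of the normal subgroup theorem of Bader and Shalom \cite[Thm~1.1]{BS}.

\begin{thm}\label{thm:BS}
Let $G_1,G_2$ be nondiscrete, compactly generated, totally disconnected locally compact groups. Suppose that every nontrivial closed normal subgroup of $G_i$ is cocompact, for $i=1,2$. Then every nontrivial normal subgroup of an irreducible lattice in $G_1\times G_2$ has finite index.
\end{thm}

A subgroup is \emph{commensurated} if it is commensurable with each of its conjugates. For instance, this holds for a vertex stabilizer in a group acting on a connected locally finite graph. A subgroup is \emph{separable} if it is an intersection of finite index subgroups. The next statement is contained in the main theorem of Caprace, Kropholler, Reid and Wilson \cite{CKRW}.

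\begin{thm}\label{thm:CKRW}
Let $H$ be a commensurated subgroup of a finitely generated group $\Delta$. There is a normal subgroup $N$ of $\Delta$ such that $N\cap H$ has finite index in $H$, and $N$ lies in every separable subgroup of $\Delta$ that contains $H$.
\end{thm}

\subsection{Finite dimensional CAT(0) spaces}
The \emph{dimension} of a CAT(0) space is the supremum of the covering dimensions of its compact subsets \cite{Kleiner}. For a cube complex this is the usual dimension. An ultralimit of CAT(0) spaces of dimension at most $n$ has dimension at most $n$ \cite[Lem~11.1]{Lytchak}. Helly's theorem holds in the following form \cite{Kleiner, Ivanov}.

\begin{thm}\label{thm:helly}
Consider finitely many closed convex subsets of a complete CAT(0) space of dimension at most $n$. If every $n+1$ or fewer of them have a common point, then they all have a common point.
\end{thm}

An action is \emph{minimal} if there is no invariant nonempty proper closed convex subset. We need the version of Monod's superrigidity theorem \cite{Monod} given by Caprace and Lytchak \cite[Prop~1.8, Thm~1.9]{CL}.

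\begin{thm}\label{thm:superrigidity}
Let $\Lambda$ be an irreducible lattice in a product $G_1\times G_2$ of $\sigma$-compact locally compact groups. Suppose $\Lambda$ acts by isometries on a finite dimensional complete CAT(0) space $Z$ and fixes no point at infinity.
\begin{enumerate}
\item There is a nonempty invariant closed convex subset on which $\Lambda$ acts minimally.
\item If the action on $Z$ is minimal and $Z$ has no Euclidean factor, then the action extends to a continuous action of $G_1\times G_2$ by isometries.
\end{enumerate}
\end{thm}

\section{Cube complexes of colorings}\label{sec:colorings}

\subsection{The complex}
\begin{construction}\label{con:Q}
Fix integers $d\geq 1$ and $s\geq\max(d,2)$, and let
$$k=4s-2,\qquad m=dk+2s,\qquad \Omega=\integers/m.$$
Note that $k\geq 6$ and $k>s$. A \emph{coloring} of \emph{height} $h\in\{0,\dots,d\}$ is a subset $S\subset\Omega$ of size $s+hk$. The points of $S$ are \emph{black}, and the other $s+(d-h)k$ points are \emph{white}. These two sets are the \emph{color classes}. A \emph{letter} is a subset of $\Omega$ of size $k$. It is \emph{available} at $S$ if it lies in one color class, and that class then has at least $k+2$ points.

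Let $Q=Q(d,s)$ be the following cube complex. Its vertices are the colorings. For each coloring $S$ and each set of pairwise disjoint white letters $a_1,\dots,a_j$, there is a $j$-cube whose vertices are the colorings $S\cup\bigcup_{i\in I}a_i$ with $I\subset\{1,\dots,j\}$. Thus each letter $a$ available at $S$ is the \emph{label} of an edge from $S$ to the symmetric difference $S\triangle a$. This edge \emph{ascends} if $a$ is white and \emph{descends} if $a$ is black. Edges at $S$ span a cube exactly when their labels are pairwise disjoint. Hence the links are flag, and $Q$ is a compact nonpositively curved cube complex of dimension $d$.
\end{construction}

A letter is \emph{quiet} if it does not contain $k-1$ consecutive points of $\Omega$.

\begin{lem}\label{lem:quiet}
Any two colorings are joined by a path in $Q$ whose labels are quiet.
\end{lem}
\begin{proof}
Let $w_1,\dots,w_{k+1}$ be distinct points listed in cyclic order, and form $V$ from them by omitting $w_1$ and $w_{k/2+1}$. Then $V\cup\{p\}$ is quiet for every $p\notin\{w_1,\dots,w_{k+1}\}$. Indeed, a string of consecutive points in it lies in one of the two arcs between the omitted points, and so has at most $k/2+1<k-1$ points.

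A coloring of positive height has at least $k+2$ black points, so it has a quiet black letter. It therefore suffices to join colorings $S,S'$ of height $0$ with $S-S'=\{p\}$ and $S'-S=\{q\}$. As $m-s-1\geq k+1$, we can choose the $w_i$ outside $S\cup S'$. The path with labels $V\cup\{q\}$ and $V\cup\{p\}$ then goes from $S$ to $S'$.
\end{proof}

In particular $Q$ is connected. Let $X=X(d,s)$ be its universal cover, with a base vertex $o$ of height $0$. Each vertex $x$ of $X$ has a coloring $S(x)$. We write $xa$ for the other end of the edge at $x$ labeled $a$.

\begin{lem}\label{lem:raag}
Let $\Theta$ be a simplicial graph with at most $d$ vertices. For each vertex $v$ there is a set $E_v\subset\Omega$ and an element $g_v\in\pi_1Q$, represented by a loop whose labels lie in $E_v$, with the following properties. The sets $E_v,E_w$ are disjoint when $v,w$ are adjacent. For each $n\geq1$ the elements $g_v^n$ generate a copy of the right-angled Artin group on $\Theta$.
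\end{lem}
\begin{proof}
We use the coloring $S(o)$. Choose sets $V_v$ of $k-2$ white points so that $V_v\cap V_w=\emptyset$ exactly when $v,w$ are adjacent, using one common point for each nonadjacent pair. Choose further distinct points $p_v,p_v',q_v,q_v'$, where $p_v$ is black and the others are white. There are enough points since $d\leq s<k$. Let $E_v=V_v\cup\{p_v,p_v',q_v,q_v'\}$ and let $g_v$ be the loop with labels
$$V_v\cup\{p_v',q_v'\},\quad V_v\cup\{p_v,q_v'\},\quad V_v\cup\{p_v,q_v\},\quad V_v\cup\{p_v',q_v\}.$$
Loops whose labels lie in disjoint subsets of $\Omega$ span a torus of squares, so $g_v$ and $g_w$ commute when $v,w$ are adjacent.

Reading labels gives a homomorphism from $\pi_1Q$ to the right-angled Coxeter group that is generated by the letters and in which disjoint letters commute. The displayed letters generate a graph product over $\Theta$, where each vertex group is a free product of four groups of order $2$. The image of $g_v^n$ is an infinite order element of its vertex group. These images therefore generate the right-angled Artin group on $\Theta$, and so do the $g_v^n$.
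\end{proof}

\subsection{Automorphisms}
For a letter $a$, we regard $\Sym(a)$ and $\Alt(a)$ as groups of permutations of $\Omega$ that are supported in $a$.

\begin{defn}\label{defn:U}
Let $U$ be the set of $g\in\Aut(X)$ for which there are \emph{local permutations} $\sigma(g,x)\in\Sym(\Omega)$ such that the following hold for each vertex $x$ and each letter $a$ available at $x$:
\begin{enumerate}
\item $\sigma(g,x)$ maps $S(x)$ to $S(gx)$;
\item $g$ maps the edge at $x$ labeled $a$ to the edge at $gx$ labeled $\sigma(g,x)(a)$;
\item $\sigma(g,xa)$ and $\sigma(g,x)$ agree outside $a$.
\end{enumerate}
\end{defn}

The permutation $\sigma(g,x)$ is determined by the restriction of $g$ to the ball of radius $2$ about $x$. Indeed, (2) determines it on a color class with more than $k$ points. A class with $s$ points becomes part of a class with $s+k$ points at any neighbor of $x$, and (3) then applies. It follows that $\sigma(gh,x)=\sigma(g,hx)\sigma(h,x)$, and that $U$ is a closed subgroup of $\Aut(X)$. Note that $U$ preserves heights.

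\begin{lem}\label{lem:displace}
Let $g\in U$ be nontrivial. Then some power of $g$ displaces a halfspace. If $g$ fixes a vertex, then $g$ itself displaces a halfspace.
\end{lem}
\begin{proof}
Suppose $g$ fixes a vertex. Then $g$ fixes some vertex $x$ and moves an edge at $x$. So $\sigma=\sigma(g,x)$ moves a point $p$ of a color class with more than $k$ points. Choose $q\notin\{p,\sigma p\}$ in this class, and a letter $a$ in this class that contains $p,q,\sigma q$ but not $\sigma p$. The letters $a$ and $\sigma a$ are distinct and intersect. Hence $g$ displaces $\hh_e$, where $e$ is the edge leaving $x$ with label $a$.

Suppose $g$ fixes no vertex. Each cube has a unique lowest vertex, so $g$ stabilizes no cube and is hyperbolic. Consider a hyperplane crossing an axis of $g$. Two of its first $d+1$ translates are disjoint, so $g^n\hh\subsetneq\hh$ for some $n$ and some halfspace $\hh$. Choose a halfspace $\kk$ that is maximal subject to $g^n\hh\subset\kk\subsetneq\hh$. No hyperplane separates the hyperplanes of $\hh$ and $\kk$, so $\hh^c=\hh_e$ and $\kk=\hh_f$ for edges $e,f$ leaving a common vertex. Their labels share a point, and a third edge $f'$ at this vertex has a label containing that point. Then $\hh_{f'}\subset\hh-g^n\hh$, and so $g^n$ displaces $\hh_{f'}$.
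\end{proof}

For oriented edges, write $e\to f$ if $f$ starts where $e$ ends, and their labels are distinct and intersect. In this case $\hh_f\subset\hh_e$, and exactly one of $e,f$ ascends. For each $e$ there is such an $f$.

\begin{lem}\label{lem:compress}
Suppose $M\subset U$ is a subgroup acting freely and cocompactly on $X$. For any halfspaces $\hh,\kk$ there exists $g\in M$ with $g\kk\subset\hh$.
\end{lem}
\begin{proof}
Write $\hh\sim\kk$ if each of them contains an $M$-translate of the other. If $e\to f$, then the number of successors of $e$ equals the number of predecessors of $f$. Both numbers count the other letters that meet a given letter within one color class. Moving to a uniformly random successor therefore defines a doubly stochastic Markov chain on the finite set of oriented edges of $M\backslash X$. All states of such a chain are recurrent. So whenever $e\to f$, a sequence of successors leads from $f$ to a translate of $e$, and $\hh_e\sim\hh_f$.

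Thus $\hh_e^c\sim\hh_f$ when $e,f$ leave the same vertex and have distinct intersecting labels. Any $e$ belongs to a triple $e,f,f'$ of edges that are pairwise of this kind, and then $\hh_e\sim\hh_f^c\sim\hh_{f'}\sim\hh_e^c$. We may therefore view $\sim$ as an equivalence relation on hyperplanes. It relates the hyperplanes dual to two edges at a vertex if their labels intersect. If the labels are disjoint, then the edges span a square. Both labels are white at its lowest corner, and a third white letter meets both, so the two hyperplanes are again equivalent. As $X$ is connected, there is only one equivalence class.
\end{proof}

\section{Flexible groups}\label{sec:flexible}

Let $G$ be a closed subgroup of $U$. For a subcomplex or a set of vertices $C$, let
$$G[C]=\{g\in G\ :\ gx=x\text{ and }\sigma(g,x)=1\text{ for each vertex }x\in C\}.$$
Let $e$ be an edge leaving $x$ with label $a$. Each $g\in G[x]$ fixes $e$, and $g\mapsto\sigma(g,xa)$ is a continuous homomorphism
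$$\rho_e\colon G[x]\to\Sym(a).$$

\begin{defn}
The closed subgroup $G$ is \emph{flexible} if $\rho_e(G[\hh_e^c])\supset\Alt(a)$ for each oriented edge $e$, where $a$ is the label of $e$.
\end{defn}

\subsection{A local criterion}
The following plays the role that the density criterion of \cite[\S3.3]{BM1} plays for trees.

\begin{lem}\label{lem:criterion}
Let $G\subset U$ be closed. Suppose $\rho_e(G[f])\supset\Alt(a)$ whenever $e,f$ are distinct edges leaving the same vertex and $a$ is the label of $e$. Then $G$ is flexible.
\end{lem}
\begin{proof}
We begin with an observation. Let $J$ be an outermost hyperplane of a finite convex subcomplex $C$. Each $g\in G[C-J]$ fixes $C$ pointwise. The edges of $C$ dual to $J$ are connected by squares of $C$, and adjacent sides of a square have disjoint labels. By Definition~\ref{defn:U}(3), the permutation $\rho_f(g)$ is therefore the same for all these edges $f$, oriented away from $C-J$. So for any such $f$,
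\begin{equation}\label{eq:kernel}
G[C]=G[C-J]\cap\ker\rho_f .
\end{equation}

We claim that $\rho_e(G[C])\supset\Alt(a)$ whenever $C$ is a finite convex subcomplex and $e$ is an edge with label $a$ from a vertex $x\in C$ to a vertex outside $C$. The lemma follows from the claim, because $\hh_e^c$ is exhausted by such subcomplexes and $G[x]$ is compact. We use induction on the number $n$ of hyperplanes crossing $C$. The hypothesis covers $n\leq1$, so let $n\geq2$.

\emph{Case 1: Two hyperplanes $J,J'$ of $C$ are outermost from $x$.}
By \eqref{eq:kernel}, the groups $G[C-J]$ and $G[C-J']$ are normal in $G[C-J-J']$ and their intersection is $G[C]$. Hence their commutator lies in $G[C]$. By induction, the image of each of them under $\rho_e$ contains $\Alt(a)$. The claim holds since $\Alt(a)$ is perfect.

\emph{Case 2: Only one hyperplane $J$ of $C$ is outermost from $x$.}
Let $C_0=C-J$, and let $f$ be an edge of $C$ that is dual to $J$ and leaves a vertex $y\in C_0$. Let $J_0$ be a hyperplane of $C_0$ that is outermost from $x$. As $J_0$ separates $x$ from $J$, there is an edge $f_0$ dual to $J_0$ from $C_0-J_0$ to $y$. Let $c,c_0$ be the labels of $f,f_0$. These edges are distinct and do not span a square, so $c\cap c_0$ is a nonempty proper subset of $c_0$. By induction there exists $u\in G[C_0-J_0]$ such that $\rho_{f_0}(u)$ moves $c$. Thus $u$ fixes $C_0$ pointwise and $uf\neq f$.

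Let $C'=uC$. Its $n$ hyperplanes are those of $C_0$ together with $uJ$, so $f$ leads out of $C'$. The hyperplane $uJ$ is outermost from $y$ in $C'$. Nothing separates $y$ from $uJ$, so some hyperplane of $C_0$ is also outermost from $y$ in $C'$. Case~1 applies to $C'$ and $f$, and gives $\rho_f(G[C'])\supset\Alt(c)$. By \eqref{eq:kernel}, the subgroup $G[C]G[C']$ has index at most $2$ in $G[C_0]$.

Since $\rho_e(G[C_0])\supset\Alt(a)$ by induction, $\rho_e$ is nontrivial on $G[C]G[C']$. But $G[C']=uG[C]u^{-1}$ with $u\in G[x]$, so $\rho_e$ is nontrivial on $G[C]$. Now $\rho_e(G[C])$ is a nontrivial subgroup of $\Sym(a)$ that is normalized by $\Alt(a)$. It contains $\Alt(a)$ because $k\geq 5$.
\end{proof}

\subsection{Generators and normal subgroups}
A \emph{flag} is an ascending path $x_0,\dots,x_d$ in $X$ from height $0$ to height $d$. Every edge lies in a flag.

\begin{lem}\label{lem:flags}
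Let $G$ be flexible. Then $G$ is nondiscrete and acts transitively on flags. Moreover, $G$ is generated by compact subgroups $P_0,\dots,P_d$, any $d$ of which lie in a compact subgroup.
\end{lem}
\begin{proof}
Every finite set of vertices is disjoint from some halfspace, so $G$ is nondiscrete.

Let $a$ be available at a vertex $y$. Applying flexibility to the edge from $ya$ to $y$, we see that every element of $\Alt(a)$ is the local permutation at $y$ of an element fixing $y$. So the same holds for the alternating group of each color class with more than $k$ points. In particular, the stabilizer of $y$ is transitive on the ascending edges at $y$ and on the descending edges at $y$. A nontrivial path between vertices of the same height has an interior vertex where the height is locally extremal, and the stabilizer of that vertex folds the path to a shorter one. Hence $G$ is transitive on the vertices of each height. The flags from a vertex $x_0$ of height $0$ correspond to the sequences of $d$ pairwise disjoint white letters at $x_0$. The alternating group of the white class is transitive on these sequences, so $G$ is transitive on flags.

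Call two flags \emph{adjacent} if they differ in exactly one vertex. We show that any two flags are joined by a sequence of adjacent flags. As $X$ is connected, it suffices to treat flags through a common vertex $y$. The part of such a flag above $y$ is a sequence of disjoint white letters at $y$ that leaves $s$ white points unused. We obtain an adjacent flag by transposing two consecutive letters, or by replacing the last letter with another white letter disjoint from the earlier ones. These moves let us exchange any used point with any unused point, so they connect all such sequences. The part below $y$ is handled in the same way.

Fix a flag $x_0,\dots,x_d$ and let $P_i$ be the pointwise stabilizer of $\{x_j: j\neq i\}$. Each flag adjacent to this one is its translate by an element of some $P_i$. So the $P_i$ generate a subgroup that is transitive on flags and contains the stabilizer of a flag, and this subgroup is $G$. Finally, all the $P_i$ with $i\neq j$ fix $x_j$.
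\end{proof}

The next argument is Helly's theorem used as in \cite{Farb}.

\begin{cor}\label{cor:helly}
Every continuous action of a flexible group by isometries on a complete CAT(0) space of dimension less than $d$ has a fixed point.
\end{cor}
\begin{proof}
Compact subgroups have bounded orbits and hence fixed points. So any $d$ of the fixed sets of $P_0,\dots,P_d$ intersect, and Theorem~\ref{thm:helly} applies.
\end{proof}

The commutator calculation below goes back to Tits \cite{Tits}, and was used for spaces with walls by Haglund and Paulin \cite{HP}.

\begin{lem}\label{lem:normal}
Every nontrivial closed normal subgroup $N$ of a flexible group $G$ is flexible. In particular $N$ is cocompact in $G$.
\end{lem}
\begin{proof}
An ascending edge that starts at positive height spans a square with a descending edge. So each hyperplane is dual to the first edge of some flag. By Lemma~\ref{lem:flags} there are two $G$-orbits of halfspaces $\hh_e$, according as $e$ ascends or descends. Using the relation $e\to f$, we see that each halfspace contains a member of both orbits. By Lemma~\ref{lem:displace}, an element of $N$ displaces some halfspace. As $N$ is normal, every halfspace $\hh_e$ is displaced by some $g\in N$.

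Let $u,v\in G[\hh_e^c]$. The element $gu^{-1}g^{-1}$ is supported in $g\hh_e$, so it commutes with $u$ and $v$. Hence $[u,v]=[u\,gu^{-1}g^{-1},v]\in N$. Thus $N[\hh_e^c]$ contains the commutator subgroup of $G[\hh_e^c]$, and $N$ is flexible because $\Alt(a)$ is perfect. By Lemma~\ref{lem:flags}, $N$ acts cocompactly on $X$, so $G/N$ is compact.
\end{proof}

\section{Construction of the lattice}\label{sec:lattice}

Fix $D\geq3$, and let
$$d_1=\lceil D/2\rceil,\qquad d_2=\lfloor D/2\rfloor,\qquad s_1=d_2+1,\qquad s_2=d_1+1.$$
Let $r_i=2s_i-1$. We write $Q_i,X_i,U_i,o_i,k_i$ for the objects of Section~\ref{sec:colorings} with parameters $(d_i,s_i)$. Then $k_i=2r_i$, and $d_ik_i+2s_i=r_1r_2+1$ for both values of $i$. So the two complexes use the same set
$$\Omega=\integers/m,\qquad m=r_1r_2+1.$$
We call the letters of $X_1$ \emph{horizontal} and those of $X_2$ \emph{vertical}, and we regard the two alphabets as disjoint.

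\subsection{The tiles}
For $i\in\Omega$, let $\tau_i$ be the transposition of $i$ and $i+1$. Let $I(c,r)$ be the \emph{interval} $\{c-r+1,\dots,c+r\}\subset\Omega$. We attach a permutation $\alpha_a$ to each horizontal letter $a$, and a permutation $\beta_b$ to each vertical letter $b$, as follows:
$$\alpha_a=\tau_j\ \text{ if }a=I(-r_1j,\,r_1),\qquad\qquad \beta_b=\tau_i\ \text{ if }b=I(r_2i,\,r_2).$$
All letters that are not intervals get the identity. As $r_1r_2\equiv-1$ modulo $m$, both $r_1$ and $r_2$ are units. So in each alphabet we have defined a bijection from the intervals to the transpositions $\tau_i$.

\begin{lem}\label{lem:pattern}
\mbox{}
\begin{enumerate}
\item\label{it:commute} If $a,\tilde a$ are disjoint then $\alpha_a,\alpha_{\tilde a}$ commute. If $b,\tilde b$ are disjoint then $\beta_b,\beta_{\tilde b}$ commute.
\item\label{it:junction} If $\alpha_a(b)\neq b$ then $\beta_b\in\Sym(a)$. If $\beta_b(a)\neq a$ then $\alpha_a\in\Sym(b)$.
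\end{enumerate}
\end{lem}
\begin{proof}
The transpositions $\tau_j,\tau_{j'}$ commute unless $j'=j\pm1$. In that case the corresponding intervals have $2r_i$ points and differ by a shift of $r_i$, so they intersect. This proves \eqref{it:commute}.

For \eqref{it:junction} we may assume that $a=I(-r_1j,r_1)$ and $b=I(r_2i,r_2)$. Note that $\tau_\ell$ moves $I(c,r)$ exactly when $\ell=c\pm r$, and that $\tau_{c\pm1}$ is supported in $I(c,r)$ when $r\geq2$. If $\tau_j$ moves $b$, then $j=r_2i\pm r_2$. Multiplying by $r_1$ gives $i=-r_1j\mp1$, so $\tau_i\in\Sym(a)$. If $\tau_i$ moves $a$, then $i=-r_1j\pm r_1$. Multiplying by $r_2$ gives $j=r_2i\pm1$, so $\tau_j\in\Sym(b)$.
\end{proof}

The rest of the section uses only Lemma~\ref{lem:pattern} and the two bijections, so it is symmetric in the two factors.

A \emph{tile} is a square with a horizontal letter $a$ on the bottom, a vertical letter $b$ on the left, $a'=\beta_b(a)$ on the top, and $b'=\alpha_a(b)$ on the right. If $b'\neq b$ then $\alpha_a$ moves both $b$ and $b'$, so $\beta_b$ and $\beta_{b'}$ both lie in $\Sym(a)$. Hence in every tile
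\begin{equation}\label{eq:tile}
\beta_b,\beta_{b'}\text{ agree outside }a,\qquad\text{and}\qquad\alpha_a,\alpha_{a'}\text{ agree outside }b.
\end{equation}
In particular $\beta_{b'}(a)=a'$ and $\alpha_{a'}(b)=b'$. So the reflection of a tile in either axis is a tile.

\begin{lem}\label{lem:frames}
There are functions $\phi,\psi$ from the vertices of $X_1\times X_2$ to $\Sym(\Omega)$, with $\phi(x,o_2)=1$ and $\psi(o_1,y)=1$, that have the following properties. Let $a$ be available at $x$ and let $b$ be available at $y$. Put $a^*=\phi(x,y)(a)$ and $b^*=\psi(x,y)(b)$. Then
\begin{enumerate}
\item $\phi(xa,y)$ agrees with $\phi(x,y)$ outside $a$, and $\psi(xa,y)=\alpha_{a^*}\psi(x,y)$;
\item $\psi(x,yb)$ agrees with $\psi(x,y)$ outside $b$, and $\phi(x,yb)=\beta_{b^*}\phi(x,y)$.
\end{enumerate}
\end{lem}
\begin{proof}
For a word $w=a_1\cdots a_n$ let $\alpha_w=\alpha_{a_n}\cdots\alpha_{a_1}$, and define $\beta_w$ similarly. A \emph{move} on a word inserts or deletes a subword $aa$, or transposes two consecutive disjoint letters. By Lemma~\ref{lem:pattern}\eqref{it:commute}, moves do not change $\alpha_w$ or $\beta_w$.

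Let $u$ and $v$ be the words read along paths from $o_1$ to $x$ and from $o_2$ to $y$. There is a unique rectangle of tiles with bottom $u$ and left side $v$. Let $u'$ be its top and let $v'$ be its right side. We define $\phi(x,y)=\beta_{v'}$ and $\psi(x,y)=\alpha_{u'}$.

The words $u,v$ are determined up to moves. To see that $\phi,\psi$ are well defined, it suffices by symmetry to show that a move on $u$ leaves $v'$ unchanged and changes $u'$ by a move. It is enough to check this for one row of two tiles, with left side $b$. If the bottom is $aa$, then the second tile is the reflection of the first. So the right side is $b$ and the top is a repeated letter. If the bottom is $a\tilde a$ with $a,\tilde a$ disjoint, then the top is $\beta_b(a)\beta_b(\tilde a)$ by \eqref{eq:tile}, and the right side is $\alpha_{\tilde a}\alpha_a(b)$. Transposing $a$ and $\tilde a$ transposes the two disjoint letters on the top, and leaves the right side unchanged.

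Passing from $x$ to $xa$ adds a column whose bottom is $a$, whose left side is $v'$, and whose top is $\beta_{v'}(a)=a^*$. This gives the formula for $\psi$ in (1). The statement about $\phi$ follows by applying \eqref{eq:tile} to the successive tiles in the column. The proof of (2) is the same.
\end{proof}

\subsection{The group}
\begin{construction}\label{con:Gamma}
In the notation of Lemma~\ref{lem:frames}, the \emph{name} of the horizontal edge from $(x,y)$ to $(xa,y)$ is $a^*$, and the name of the vertical edge from $(x,y)$ to $(x,yb)$ is $b^*$. The name does not depend on which endpoint is used. The \emph{type} of the vertex $(x,y)$ is the pair of colorings
$$(T_1,T_2)=\big(\phi(x,y)(S(x)),\ \psi(x,y)(S(y))\big).$$
Let $\Gamma$ be the group of automorphisms of $X_1\times X_2$ that preserve names and types.
\end{construction}

\begin{lem}\label{lem:lattice}
The group $\Gamma$ acts freely and cocompactly on $X_1\times X_2$, and is transitive on the vertices of each type. It lies in $U_1\times U_2$, and for $\gamma=(\gamma_1,\gamma_2)\in\Gamma$ we have
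\begin{equation}\label{eq:sigma}
\sigma(\gamma_1,x)=\phi\big(\gamma(x,y)\big)^{-1}\phi(x,y).
\end{equation}
\end{lem}
\begin{proof}
Lemma~\ref{lem:frames} gives the following description of the neighborhood of a vertex of type $(T_1,T_2)$. There is one edge for each horizontal letter $a$ available at $T_1$, and one for each vertical letter $b$ available at $T_2$. The edges with these names lead to vertices of types
$$(T_1\triangle a,\ \alpha_aT_2)\qquad\text{and}\qquad(\beta_bT_1,\ T_2\triangle b).$$
Here we use that two permutations agreeing outside an available letter have the same effect on the coloring. Two horizontal edges span a square exactly when their names are disjoint, and opposite sides of this square have the same name. The same holds for two vertical edges. A horizontal edge and a vertical edge always span a square, and the names of its sides form a tile.

Let $z,z'$ be vertices of the same type. Each path from $z$ has a unique companion from $z'$ with the same names and types. By the above description, backtracks and boundaries of squares correspond to backtracks and boundaries of squares. As $X_1\times X_2$ is simply connected, we obtain a map of $1$-skeleta sending $z$ to $z'$, and its inverse is obtained in the same way. It extends over the cubes to an element of $\Gamma$. There are finitely many types, so the action is cocompact. An element of $\Gamma$ that stabilizes a cube fixes the vertex where both heights are least, and is therefore trivial.

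Each $\gamma\in\Gamma$ preserves the horizontal and vertical edges, so $\gamma=(\gamma_1,\gamma_2)$. For fixed $y$, the right side of \eqref{eq:sigma} satisfies Definition~\ref{defn:U}: conditions (1) and (2) hold because $\gamma$ preserves types and names, and (3) follows from Lemma~\ref{lem:frames}(1). So $\gamma_1\in U_1$, and likewise $\gamma_2\in U_2$.
\end{proof}

Let $L\subset\Gamma$ be the stabilizer of $X_1\times\{o_2\}$. Horizontal names and labels coincide on this subcomplex, so $L$ acts on it by deck transformations of $X_1\to Q_1$. The action is free and cocompact. We may thus regard $L$ as a finite index subgroup of $\pi_1Q_1$.

Let $G_i$ be the closure of the projection of $\Gamma$ to $U_i$. Then $\Gamma$ is an irreducible lattice in $G_1\times G_2$.

\begin{lem}\label{lem:dense}
The groups $G_1$ and $G_2$ are flexible.
\end{lem}
\begin{proof}
By symmetry we treat only $G=G_1$.

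\emph{Step 1: If $x,x'$ are vertices and $\pi\in\Sym(\Omega)$ maps $S(x)$ to $S(x')$, then some $g\in G$ has $gx=x'$ and $\sigma(g,x)=\pi$.}
Along a vertical path, the second coordinate of the type follows the path in $Q_2$ whose labels are the names. Each edge with name $b$ multiplies $\phi$ on the left by $\beta_b$, and this is trivial when $b$ is quiet. Write $\pi$ as a product of transpositions $\tau_i$. Starting at $(x,o_2)$, traverse vertical edges named by the corresponding intervals. By Lemma~\ref{lem:quiet}, we can insert quiet edges so that each interval is available when it is needed. We can also finish with quiet edges so that the second coordinate of the type is that of $(x',o_2)$. We arrive at a vertex $(x,y)$ with $\phi(x,y)=\pi$, which has the same type as $(x',o_2)$. By \eqref{eq:sigma}, the element of $\Gamma$ sending $(x,y)$ to $(x',o_2)$ is as required.

For an edge $e$ leaving $x$ with label $a$, let $K_e$ be the group of those $g\in G[x]$ with $\rho_f(g)=1$ for all other edges $f$ leaving $x$.

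\emph{Step 2: The group $\rho_e(K_e)$ contains a transposition.}
Choose a vertical interval $b$ and a horizontal interval $a_0$ such that $b'=\alpha_{a_0}(b)$ differs from $b$. By Step~1 we may assume that $e$ has label $a_0$. The letter $b'$ consists of $k_2-1$ consecutive points and one further point. This point is separated from the others by a gap of size $1$ on one side, and by a gap of size $m-k_2-1\geq 3$ on the other. So $b'$ is not an interval, and $\alpha_a(b')$ is an interval only when $a=a_0$. Note also that no $\alpha_a$ sends a quiet letter to an interval.

By Lemma~\ref{lem:quiet}, there is a vertical path from $(x,o_2)$ in which one edge is named $b'$ and all others have quiet names, and along which the second coordinate of the type returns to its initial value. Let $(x,y)$ be its endpoint. None of the names is an interval, so $\phi=1$ along the path, and $(x,y)$ has the type of $(x,o_2)$. Let $\gamma\in\Gamma$ send $(x,y)$ to $(x,o_2)$. Then $\gamma_1\in G[x]$ by \eqref{eq:sigma}.

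Let $a$ be available at $x$. Again by \eqref{eq:sigma}, we have $\sigma(\gamma_1,xa)=\phi(xa,y)$. The names on the parallel path from $(xa,o_2)$ to $(xa,y)$ are the images under $\alpha_a$ of the names on our path. Hence $\phi(xa,y)$ is the transposition $\beta_b$ if $a=a_0$, and is trivial otherwise. So $\gamma_1\in K_e$ and $\rho_e(\gamma_1)=\beta_b$.

\emph{Step 3: Conclusion.}
Let $\pi\in\Sym(a)$. By Step~1, some element of $G$ fixes $xa$ and has local permutation $\pi$ there. It fixes $e$, and so it normalizes $K_e$. Hence $\rho_e(K_e)$ is normal in $\Sym(a)$, and equals $\Sym(a)$ by Step~2. Since $K_e\subset G[f]$ for each other edge $f$ leaving $x$, Lemma~\ref{lem:criterion} applies.
\end{proof}

\section{Main theorem}\label{sec:main}

We keep the notation of Section~\ref{sec:lattice}.

\begin{lem}\label{lem:just infinite}
Let $\Gamma'$ be a finite index normal subgroup of $\Gamma$. The closures of its two projections are flexible, and every nontrivial normal subgroup of $\Gamma'$ has finite index. Moreover, $\Gamma$ acts faithfully on each $X_i$.
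\end{lem}
\begin{proof}
The closure of the projection of $\Gamma'$ is a nontrivial closed normal subgroup of $G_i$. It is flexible by Lemmas~\ref{lem:dense} and~\ref{lem:normal}. By Lemmas~\ref{lem:flags} and~\ref{lem:normal}, the two closures satisfy the hypotheses of Theorem~\ref{thm:BS}, and $\Gamma'$ is an irreducible lattice in their product. Finally, the kernel of the action of $\Gamma$ on $X_i$ has infinite index, and so is trivial.
\end{proof}

The idea of playing a separable centralizer against the irreducibility of a lattice comes from \cite{WiseThesis}. In our case the centralizer is already present in the first factor.

\begin{lem}\label{lem:not rf}
The group $\Gamma$ is not residually finite.
\end{lem}
\begin{proof}
As $d_1\geq2$, we can apply Lemma~\ref{lem:raag} to $Q_1$ and a graph with a single edge $\{v,w\}$. Let $Y$ be the set of vertices of $X_1$ that are reached from $o_1$ by paths whose labels lie in $E_v$. Let $P\subset\pi_1Q_1$ be the subgroup represented by loops whose labels lie in $E_v$. Then $P$ is infinite and finitely generated, acts on $Y$ with finitely many orbits, and commutes with $g_w$. Let $H=P\cap L$, and let $z\in L$ be a nontrivial power of $g_w$.

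Let $M$ be the group of $\gamma\in\Gamma$ with $\gamma_1o_1=o_1$ and $\sigma(\gamma_1,o_1)=1$. It has finite index in the stabilizer of $\{o_1\}\times X_2$. So it acts freely and cocompactly on $X_2$, and is finitely generated. For $\gamma\in M$ and $x\in Y$, Definition~\ref{defn:U}(3) shows that $\sigma(\gamma_1,x)$ is supported in $E_v$. Hence $M$ preserves $Y$.

Consider the finitely generated group $\Delta=\langle H,M\rangle$. It preserves $Y$. The subgroup $\Delta\cap L$ acts freely on $Y$ and $H$ has finitely many orbits there, so $H$ has finite index in $\Delta\cap L$. The latter is the stabilizer of $o_2$ for the action of $\Delta$ on $X_2$. Hence $H$ is commensurated in $\Delta$. Let $N\subset\Delta$ be the normal subgroup provided by Theorem~\ref{thm:CKRW}, and choose a nontrivial $g\in N\cap H$.

Suppose that $\Gamma$ is residually finite. Then the centralizer of $z$ is separable in $\Gamma$, so its intersection with $\Delta$ is separable in $\Delta$. This intersection contains $H$, and therefore contains $N$. Thus $z$ commutes with $\mu g\mu^{-1}$ for all $\mu\in M$.

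We now look at the action on $X_2$. Both $z$ and $g$ fix $o_2$, and both act nontrivially by Lemma~\ref{lem:just infinite}. By Lemma~\ref{lem:displace}, $z$ displaces a halfspace $\hh$ and $g$ displaces a halfspace $\kk$. By Lemma~\ref{lem:compress} there exists $\mu\in M$ with $\mu\kk^c\subset\hh$. The set of vertices fixed by $\mu g\mu^{-1}$ is nonempty and lies in $\mu\kk^c\subset\hh$. It is invariant under $z$, which is impossible because $z$ displaces $\hh$.
\end{proof}

\begin{thm}\label{thm:main}
For each $D\geq3$ there is a compact nonpositively curved cube complex of dimension $D$ whose fundamental group $\Lambda$ has the following properties:
\begin{enumerate}
\item\label{it:simple} $\Lambda$ is simple.
\item\label{it:cd} $\Lambda$ has cohomological dimension $D$.
\item\label{it:raag} $\Lambda$ contains every right-angled Artin group on at most $\lceil D/2\rceil$ generators.
\item\label{it:fixed} Every action of $\Lambda$ by isometries on a complete CAT(0) space of dimension less than $\lfloor D/2\rfloor$ has a fixed point.
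\end{enumerate}
\end{thm}

\begin{proof}
Let $\Lambda$ be the intersection of the finite index subgroups of $\Gamma$. It is nontrivial by Lemma~\ref{lem:not rf}, so it has finite index by Lemma~\ref{lem:just infinite}. By Lemma~\ref{lem:lattice}, the quotient $\Lambda\backslash(X_1\times X_2)$ is a compact nonpositively curved cube complex of dimension $d_1+d_2=D$ with fundamental group $\Lambda$.

\eqref{it:simple} By Lemma~\ref{lem:just infinite}, a nontrivial normal subgroup of $\Lambda$ has finite index in $\Lambda$, and hence in $\Gamma$. So it equals $\Lambda$.

\eqref{it:cd} The groups $\Lambda$ and $\pi_1Q_1\times\pi_1Q_2$ both act freely and cocompactly on the contractible complex $X_1\times X_2$. The cohomological dimension of each is therefore the largest $j$ with $H^j_c(X_1\times X_2;\integers)\neq0$, by \cite[Ch.~VIII, \S7]{Brown}. This number is at most $D$. It is at least $D$ because $\pi_1Q_i$ contains $\integers^{d_i}$ by Lemma~\ref{lem:raag}.

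\eqref{it:raag} The group $\Lambda\cap L$ has finite index in $\pi_1Q_1$, so it contains the elements $g_v^n$ of Lemma~\ref{lem:raag} for a suitable $n$.

\eqref{it:fixed} Let $n$ be the least dimension of a complete CAT(0) space on which $\Lambda$ acts without a fixed point, and suppose $n<d_2$. A finitely generated linear group is residually finite, so every action of $\Lambda$ on a Euclidean space by isometries is trivial. By the minimality of $n$, we obtain the following.

\smallskip
\noindent$(*)$ If $j\geq1$ and $\Lambda$ acts on a complete CAT(0) space $Z'\times\reals^j$ of dimension at most $n$, preserving the product decomposition, then $\Lambda$ has a fixed point.
\smallskip

Let $\Lambda$ act without a fixed point on a complete CAT(0) space $Z$ of dimension $n$. Fix a finite generating set of $\Lambda$, and let $\delta(p)$ be the greatest distance that a generator moves $p\in Z$. For each $i\geq 1$ there is a point $p_i$ such that $\delta\geq\delta(p_i)/2$ on the ball of radius $i\,\delta(p_i)$ about $p_i$. Otherwise, repeatedly halving $\delta$ would produce a Cauchy sequence converging to a fixed point. Replacing $Z$ with an ultralimit of the pointed spaces $(Z,\dist/\delta(p_i),p_i)$, we may assume that $\delta\geq\frac12$ everywhere.

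Suppose $\Lambda$ fixes the endpoint of a geodesic ray $c$. Each element of $\Lambda$ has bounded displacement along $c$, so $\Lambda$ acts on an ultralimit of the pointed spaces $(Z,c(i))$, still with $\delta\geq\frac12$. This ultralimit contains a line that is parallel to all its translates. The union of the lines parallel to it is an invariant closed convex subset $Z'\times\reals$, and $\Lambda$ preserves this decomposition \cite[II.2.14]{BH}. This contradicts $(*)$. So $\Lambda$ fixes no point at infinity.

Let $G_1',G_2'$ be the closures of the projections of $\Lambda$. They are flexible by Lemma~\ref{lem:just infinite}. By Theorem~\ref{thm:superrigidity}(1), we may assume that the action on $Z$ is minimal. Isometries preserve the splitting of $Z$ along its maximal Euclidean factor \cite[II.6.15]{BH}, so this factor is trivial by $(*)$. By Theorem~\ref{thm:superrigidity}(2), the action extends continuously to $G_1'\times G_2'$. As $n<d_2\leq d_1$, Corollary~\ref{cor:helly} shows that the fixed set of $G_1'$ is nonempty. It is closed, convex and $G_2'$-invariant, so by Corollary~\ref{cor:helly} it contains a point fixed by $G_2'$. This point is fixed by $\Lambda$, which is a contradiction.
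\end{proof}

Every virtually compact special group has a finite index subgroup that embeds in a right-angled Artin group \cite{HW}, and cubulated hyperbolic groups are virtually compact special \cite{Agol}. We therefore have the following consequence of Theorem~\ref{thm:main}.

\begin{cor}
Every cubulated hyperbolic group, and more generally every virtually compact special group, has a finite index subgroup that embeds in a simple group that does not split and is the fundamental group of a compact nonpositively curved cube complex.
\end{cor}

\section{A simple cubulated group that does not split}\label{sec:example}

\begin{exmp}\label{exmp:dim4}
Let $D=4$. Then $\Omega=\integers/26$, the letters are its subsets of size $10$, and the colorings have $3$, $13$ or $23$ black points. Both factors are the CAT(0) square complex $X(2,3)$. The horizontal interval $\{-5j-4,\dots,-5j+5\}$ carries the transposition $\tau_j$, and the vertical interval $\{5i-4,\dots,5i+5\}$ carries $\tau_i$. By Theorem~\ref{thm:main}, a finite cover of $\Gamma\backslash(X_1\times X_2)$ has a simple fundamental group that fixes a point in every tree on which it acts. This group is neither a nontrivial amalgamated product nor an HNN extension, and it has no proper finite index subgroup. Our argument does not determine the degree of the cover.
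\end{exmp}

\begin{rem}
The bound in Theorem~\ref{thm:main}\eqref{it:fixed} cannot be improved for any simple group. Let $\Lambda$ be an infinite simple group acting properly and cocompactly on a CAT(0) cube complex $X$ of dimension $D$. After passing to the essential core, the rank rigidity theorem of Caprace and Sageev \cite{CS} shows that either $\Lambda$ contains a rank one isometry, or $X$ is a product of at least two unbounded irreducible cube complexes. In the first case $\Lambda$ is virtually cyclic or acylindrically hyperbolic \cite{Sisto}, and is not simple \cite{DGO}. In the second case $\Lambda$ preserves each factor, since it has no nontrivial finite quotient. It acts cocompactly on each of them, and one has dimension at most $\lfloor D/2\rfloor$. In particular, $\Lambda$ acts on a tree without a fixed point when $D\leq3$. So Example~\ref{exmp:dim4} has the least possible dimension.
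\end{rem}

\end{document}
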